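# A Polynomial-Time Method for Linear-Size $\ell_1$ Row Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to replace a matrix $A$ with $n$ columns by a few rescaled rows while preserving $\|Ay\|_1$ for every $y$. Reis and Rothvoss recently proved that $O(n)$ rows suffice for any fixed accuracy, but their construction takes exponential time. The known efficient methods need order $n\ln n$ rows. We give a randomized polynomial-time method that reaches relative error $\varepsilon$ with $O(n\varepsilon^{-2}\ln^3(2/\varepsilon))$ rows. The method tests random signs against polynomially many local vectors built from the projector onto the column space, and resamples the signs where a test fails. Combining it with volume sampling of redundant rows, we also find in polynomial time $(1+\gamma)n$ rows whose distortion depends only on $\gamma$.

## 1. Introduction

Row sampling is a standard way to shrink problems whose data matrix is much taller than it is wide. Given an $m\times n$ matrix $A$, one looks for a matrix $\tilde A$, made of positive multiples of a few rows of $A$, such that
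$$
(1-\varepsilon)\|Ay\|_1\le\|\tilde Ay\|_1\le(1+\varepsilon)\|Ay\|_1\qquad\text{for all }y\in\mathbb R^n. \tag{1.1}
$$
Such a matrix is called an *$\ell_1$ sparsifier*. Sparsifiers are used in robust regression, in the approximation of zonotopes and in the embedding theory of Banach spaces.

At present one has to choose between a small sparsifier and a fast construction. Independent sampling is efficient, but it needs $O(n\varepsilon^{-2}\ln n)$ rows [6, 21]. For such sampling the logarithm is unavoidable because of the coupon collector effect. Reis and Rothvoss [18] showed that $O(n\varepsilon^{-2})$ rows always suffice. However, their procedure has to decide whether one zonotope contains another, which is coNP-complete [13], and they leave a polynomial-time construction open.

In this paper, we show that linear size can be reached in polynomial time. Our method achieves (1.1) with
$$
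O\!\left(\frac{n}{\varepsilon^2}\ln^3\frac2\varepsilon\right) \tag{1.2}
$$
rows (Theorem 3.2). The dependence on $n$ is optimal. The dependence on $\varepsilon$ is worse than in the existence theorem of [18] by the factor $\ln^3(2/\varepsilon)$.

We also treat the regime in which the number of rows barely exceeds the dimension. For every $0<\gamma\le1$, we find in polynomial time at most $(1+\gamma)n$ rescaled rows with distortion $\exp(O(\ln^2(2/\gamma)))$, independently of $m$ and $n$ (Theorem 3.4).

Our second result uses the idea behind the analysis of coordinate descent by Rodomanov and Kropotov [19]. An individual inverse principal submatrix may be very badly behaved, but its average under *volume sampling* is an explicit function of the eigenvalues. For subsets of full size, this identity recovers the classical projector that reproduces every vector $Ay$ and has short columns. We build our tests from truncations of this operator. For smaller subsets, the identity finds many rows that the remaining rows reproduce with small coefficients. These are the candidates for deletion in the second result.

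### 1.1. Related work

The size of $\ell_1$ sparsifiers was first studied in the language of embeddings. Schechtman [20] obtained a bound quadratic in $n$. Bourgain, Lindenstrauss and Milman [5] reduced it to $n$ times a power of $\ln n$, and Talagrand [21] to $O(n\varepsilon^{-2}\ln n)$. Cohen and Peng [6] gave fast algorithms for the last bound using Lewis weights [14]. To our knowledge, this has remained the best polynomial-time guarantee for general matrices. The bound (1.2) improves on it whenever $\ln(2/\varepsilon)=o(\ln^{1/3}n)$.

The closest work is that of Reis and Rothvoss [18]. Like them, we repeatedly discard a constant fraction of the rows by solving a discrepancy problem. They obtain a partial fractional signing from a volume estimate for a convex body, and testing membership in that body is their computational obstacle. Our proof does not use their theorem. It produces a full signing and never verifies (1.1). The short tests are checked explicitly, and all other tests hold with high probability.

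For the Euclidean norm, linear-size sparsifiers were constructed efficiently by Batson, Spielman and Srivastava [3]. The Euclidean counterpart of our signing theorem is the theorem of Marcus, Spielman and Srivastava [15]. Both rely on the quadratic structure of the norm.

Embeddings into $\ell_1^{(1+\gamma)n}$ were studied by Johnson and Schechtman [10]. The novelty that we claim in Theorem 3.4 is the polynomial running time for an arbitrary matrix. Volume sampling was introduced in [8] and can be performed in polynomial time [7]. Trace estimates like the one in Lemma 3.3 also appear in [2].

Several tools in our analysis are borrowed. Bilu and Linial [4] applied the local lemma to connected sets of a graph, and also lost a logarithm to the power $3/2$. Our random rounding is a form of Maurey's empirical method [17], and decomposition into level sets goes back to [5]. We count connected families by a tree bound in the style of Kotecký and Preiss [12]. Locating a set from a small sample resembles the container method of Kleitman and Winston [11]. The new ingredient is Lemma 4.3, which makes these local arguments applicable to a dense matrix.

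### 1.2. Contents

Section 2 describes two reduction steps and states the signing theorem on which both depend. Section 3 derives the main results from that theorem. Section 4 constructs the tests and proves that passing them implies small discrepancy. Section 5 shows how to find signs that pass the tests. Section 6 gives two examples of applications.

### 1.3. Notation

We write $[m]:=\{1,\dots,m\}$ and use $\|\cdot\|$ for the Euclidean norm. For $S\subseteq[m]$, the matrix $I_S$ consists of the columns of the identity indexed by $S$. We put $x_S:=I_S^Tx$ and $B_{S\times S}:=I_S^TBI_S$. The adjugate is denoted by $\operatorname{Adj}$, and the elementary symmetric polynomial of degree $\tau$ by $\sigma_\tau$. Scalar functions act on vectors coordinatewise.

The rows of $A$ are $a_1^T,\dots,a_m^T$. Since (1.1) concerns only the column space, we assume that $A$ has rank $n\ge1$. The letter $C$ stands for absolute constants that may change from line to line. Running time is the number of arithmetic operations, comparisons and evaluations of logarithms.

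## 2. Two steps for reducing the number of rows

**Definition 2.1 (Volume sampling).** Let $B$ be an $m\times m$ positive semidefinite matrix, and let $1\le\tau\le\operatorname{Rank}B$. We write $S\sim\operatorname{Vol}_\tau(B)$ if $S$ is a $\tau$-element subset of $[m]$ drawn with probability proportional to $\operatorname{Det}(B_{S\times S})$.

We need the following two identities. The first is classical, and the second is the key lemma of Rodomanov and Kropotov.

**Lemma 2.2 ([19, Section 3.1]).** *Let $B=Q\operatorname{Diag}(\lambda)Q^T$ with $Q$ orthogonal, and let $\lambda_{-i}$ be $\lambda$ with its $i$th entry removed. Then*
$$
\sum_{|S|=\tau}\operatorname{Det}(B_{S\times S})=\sigma_\tau(\lambda),\qquad
\sum_{|S|=\tau}I_S\operatorname{Adj}(B_{S\times S})I_S^T=Q\operatorname{Diag}\big(\sigma_{\tau-1}(\lambda_{-i})\big)_{i=1}^mQ^T .
$$

Take $B=AA^T$ and $S\sim\operatorname{Vol}_n(B)$. The operator $BI_S(B_{S\times S})^{-1}I_S^T$ recovers each $x\in\operatorname{Im}A$ from $x_S$. Its $i$th diagonal entry is the indicator of $i\in S$. For a degenerate submatrix, we have $BI_S\operatorname{Adj}(B_{S\times S})=0$. Also, $\lambda_i\sigma_{n-1}(\lambda_{-i})=\sigma_n(\lambda)$ whenever $\lambda_i\ne0$. Lemma 2.2 thus recovers the well-known formula
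$$
P:=\mathbb E\,BI_S(B_{S\times S})^{-1}I_S^T=A(A^TA)^{-1}A^T .
$$
We call this orthogonal projector the *kernel* of volume sampling for $A$. It satisfies
$$
Px=x\quad(x\in\operatorname{Im}A),\qquad \sum_jP_{ij}^2=P_{ii}=\mathbb P(i\in S). \tag{2.1}
$$

If no row is likely to be chosen by volume sampling, then the columns of $P$ are short. Our central result says that the rows can then be efficiently divided into two balanced parts.

**Theorem 2.3 (Signing theorem).** *There are an absolute constant $C_0$ and a randomized algorithm with the following property. The input is a nonzero $m\times m$ orthogonal projector $P$ with $P_{ii}\le\alpha\le1$ for all $i$, a set $V\subseteq[m]$, and $0<\delta<1$. In expected time polynomial in $m/\delta$, the algorithm returns $s\in\{-1,1\}^m$ such that, with probability at least $1-\delta$,*
$$
\Big|\sum_{i\in V}s_i|x_i|\Big|\le\eta(\alpha)\|x\|_1\quad\text{for all }x\in\operatorname{Im}P,
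\qquad \eta(\alpha):=C_0\sqrt\alpha\,\ln^{3/2}\frac2\alpha. \tag{2.2}
$$

The proof occupies Sections 4 and 5. Both reduction steps below first modify the matrix so that its kernel has a small diagonal. The first step does this by a discrete version of Lewis's change of density.

**Algorithm 1: Halve$(A)$**, for $m\ge4n$.

1. Set $\alpha:=4n/m$ and $k_i:=1$ for all $i$. Let $H$ denote the current value of $\sum_ja_ja_j^T/k_j$.
2. While some $i$ satisfies $a_i^TH^{-1}a_i>\alpha k_i^2$, increase that $k_i$ by one.
3. Form $\hat A$ by replacing each row $a_i$ with $k_i$ copies of $a_i/k_i$. Let $V$ be the set of rows with $k_i=1$.
4. Apply Theorem 2.3 to the kernel of $\hat A$, with this $\alpha$ and $V$.
5. Delete from $A$ the larger of the two sign classes of $V$, and multiply the rows of the other class by two.

The second step works for any $m>n$. Fix an absolute constant $0<\alpha_0\le1/3$ with $\eta(\alpha_0)\le1/2$.

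**Algorithm 2: Trim$(A)$**, for $d:=m-n\ge1$.

1. Set $B:=I-P$ and $\tau:=\lceil d/2\rceil$, where $P$ is the kernel of $A$.
2. Draw $S\sim\operatorname{Vol}_\tau(B)$, and let $t_i$, $i\in S$, be the diagonal entries of $(B_{S\times S})^{-1}-I$. Repeat until $\sum_{i\in S}t_i\le2n$.
3. Set $V:=\{i\in S:t_i\le4n/\tau\}$ and $k:=\lceil(1+8n/d)/\alpha_0\rceil$. Form $\hat A$ from one copy of each row in $V$ and $k$ copies of every other row.
4. Apply Theorem 2.3 to the kernel of $\hat A$, with $\alpha_0$ and $V$.
5. Delete from $A$ the larger of the two sign classes of $V$.

## 3. Analysis of the two steps

We call a step *successful* if its signs satisfy (2.2). When iterating, we allow each step a failure probability $\delta/m$, where $m$ is the initial number of rows. There are at most $m$ steps, so all of them succeed with probability at least $1-\delta$. Successful steps will preserve the rank, and we abort if the rank drops.

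### 3.1. Small relative error

**Lemma 3.1.** *Halve runs in expected polynomial time and returns a matrix $A'$ with at most $3m/4$ rows. If it is successful, then*
$$
\big|\|A'y\|_1-\|Ay\|_1\big|\le\eta(4n/m)\,\|Ay\|_1\qquad\text{for all }y.
$$

*Proof.* During the loop, $H$ only decreases in the semidefinite order. Hence $a_i^TH^{-1}a_i\ge\alpha(k_i-1)^2$ at all times, and
$$
n=\sum_i\frac{a_i^TH^{-1}a_i}{k_i}\ge\alpha\sum_i\frac{(k_i-1)^2}{k_i}\ge\frac\alpha2\sum_i(k_i-1).
$$
The loop therefore stops after at most $2n/\alpha=m/2$ increments. In particular, $|V|\ge m/2$, so at least $m/4$ rows are deleted.

We have $\hat A^T\hat A=H$. The diagonal entries of the kernel of $\hat A$ are thus $a_i^TH^{-1}a_i/k_i^2\le\alpha$. Finally, $\|\hat Ay\|_1=\|Ay\|_1$ and $\|A'y\|_1-\|Ay\|_1=\pm\sum_{i\in V}s_i|a_i^Ty|$, so (2.2) gives the claim. ∎

**Theorem 3.2 (Linear-size sparsifiers).** *Let $0<\varepsilon,\delta<1$. In expected time polynomial in $m/\delta$, one can compute a matrix $\tilde A$ of at most $Cn\varepsilon^{-2}\ln^3(2/\varepsilon)$ positively rescaled rows of $A$ that satisfies (1.1) with probability at least $1-\delta$.*

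*Proof.* Put $\alpha_*:=c\varepsilon^2/\ln^3(2/\varepsilon)$, where $c>0$ is a small absolute constant. Apply Halve while the number of rows exceeds $4n/\alpha_*$.

By Lemma 3.1, the step that precedes the last one by $j$ positions uses $\alpha\le(3/4)^j\alpha_*$. Since $\eta(t\alpha_*)\le Ct^{1/4}\eta(\alpha_*)$ for $0<t\le1$, the relative errors sum to at most $C\eta(\alpha_*)$. This is at most $\varepsilon/2$ if $c$ is small enough. The accumulated factor then lies between $1-\varepsilon/2$ and $e^{\varepsilon/2}\le1+\varepsilon$. ∎

### 3.2. Almost as few rows as columns

**Lemma 3.3.** *Trim runs in expected polynomial time and deletes at least $d/8$ rows. If it is successful, then its output $A'$ satisfies $\|A'y\|_1\le\|Ay\|_1\le(k+1)\|A'y\|_1$ for all $y$.*

*Proof.* The matrix $B$ has $d$ eigenvalues equal to one and $n$ equal to zero. The adjugates of its degenerate principal submatrices are positive semidefinite. Taking traces in Lemma 2.2 therefore gives
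$$
\mathbb E\operatorname{Tr}(B_{S\times S})^{-1}\le\frac{d\binom{d-1}{\tau-1}+n\binom d{\tau-1}}{\binom d\tau}=\tau+\frac{n\tau}{d-\tau+1}\le\tau+n .
$$
By the Woodbury formula, $H:=\sum_{j\notin S}a_ja_j^T$ is invertible and $t_i=a_i^TH^{-1}a_i\ge0$. Thus $\mathbb E\sum_{i\in S}t_i\le n$, and each draw is accepted with probability at least $1/2$. For the accepted draw, $|V|\ge\tau/2$. The deleted class $R$ consequently has at least $\tau/4\ge d/8$ elements.

Since $\hat A^T\hat A\succeq kH$, the diagonal entry of the kernel of $\hat A$ at a row $i\in V$ is at most $t_i/k\le8n/(dk)\le\alpha_0$. At a repeated row, it is at most $1/k\le\alpha_0$. So Theorem 2.3 applies, and for $x=Ay$ it gives
$$
\|x_R\|_1-\|x_{V\setminus R}\|_1\le\tfrac12\big(\|x_R\|_1+\|x_{V\setminus R}\|_1+k\|x_{[m]\setminus V}\|_1\big).
$$
As $k\ge3$, it follows that $\|x_R\|_1\le k\|x_{[m]\setminus R}\|_1$. ∎

**Theorem 3.4 (Nearly square sparsifiers).** *Let $0<\gamma\le1$ and $0<\delta<1$. In expected time polynomial in $m/\delta$, one can compute a matrix $\tilde A$ of at most $(1+\gamma)n$ positively rescaled rows of $A$ such that, with probability at least $1-\delta$,*
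$$
\|\tilde Ay\|_1\le\|Ay\|_1\le e^{C\ln^2(2/\gamma)}\|\tilde Ay\|_1\qquad\text{for all }y.
$$

*Proof.* Apply Theorem 3.2 with $\varepsilon=1/2$ and multiply the result by $2/3$. This leaves at most $Cn$ rows, with distortion at most $3$. Then apply Trim while $d>\gamma n$. By Lemma 3.3, there are at most $C\ln(2/\gamma)$ steps, and each loses a factor of at most $C/\gamma$. ∎

## 4. Discrepancy analysis

We now begin the proof of Theorem 2.3. If $\alpha$ exceeds a fixed absolute constant, then every signing satisfies (2.2), provided that $C_0$ is large. Otherwise, let $g$ be the largest power of two not exceeding $1/\alpha$. We may thus assume that $P_{ii}\le1/g$ and that $g$ exceeds any absolute constant we need. Since $\operatorname{Tr}P\ge1$, we also have $g\le m$.

The plan is to approximate the level sets of any $x\in\operatorname{Im}P$ by sums of vectors with short descriptions. Naming an arbitrary index costs $\ln m$, which is what produces the logarithm in a union bound. We instead describe indices relative to one another. The local lemma will make the first index of each connected description free.

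### 4.1. Clusters

For each *level* $l\ge0$, put
$$
r_l:=g^{2^{l+1}},\qquad\theta_l:=r_l^{-28},\qquad D_l:=\theta_l^{-4}.
$$
Thus $r_0=g^2$ and $r_{l+1}=r_l^2$. Let $P_l$ be obtained from $P$ by zeroing all entries of absolute value at most $\theta_l$. Let $G_l$ be the graph on $[m]$ whose edges are the nonzero off-diagonal positions of $P_l$. By (2.1), its balls of radius one have at most $1+\theta_l^{-2}/g\le\theta_l^{-2}$ vertices. Its balls of radius two therefore have at most $D_l$ vertices. Fix $L$ so large that $P_L=P$ and $D_L>m/\delta$.

Descriptions are made of *items*. Each item $\omega$ has a nonempty *core* $K(\omega)\subseteq[m]$ and a *length* $b(\omega)$. The items of level $l$ are of two kinds.

- An *atom* is a triple $(j,q,q')$ with $j\in[m]$ and $(q,q')\in\mathbb Z^2\setminus\{(0,0)\}$. Its core is $\{j\}$, and its length is $3\ln(1+|q|)+3\ln(1+|q'|)\ge2$. The same atoms are available at every level.
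- A *piece* of level $l$ carries a vector $\beta$ supported on its core $K$ and a matrix $M$ supported on $K\times K$. There are no pieces of level $L$. Those of lower levels are defined recursively below.

Let $\Gamma$ be a finite set of items of level $l$. We write $\beta_\Gamma$ and $M_\Gamma$ for the sums over its pieces. We write $q_\Gamma:=\sum qe_j$ and $q'_\Gamma:=\sum q'e_j$ for the sums over its atoms, where $e_j$ are the coordinate vectors. Let $K_\Gamma$ be the union of the cores, and let $U_\Gamma$ be the set of indices within distance two of $K_\Gamma$ in $G_l$. The *cost* of $\Gamma$ is
$$
\Lambda_l(\Gamma):=\sum_{\omega\in\Gamma}\Big(b(\omega)+\frac{|K(\omega)|}{D_l}+4\ln D_l\Big). \tag{4.1}
$$

Two items $\omega,\omega'$ *touch* if $U_{\{\omega\}}\cap U_{\{\omega'\}}\ne\emptyset$. A *cluster* is a finite nonempty set of items that is connected under this relation. Every finite set $\Gamma$ splits into its connected components $\Gamma_t$. These are clusters, and the sets $U_{\Gamma_t}$ are pairwise disjoint.

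To define pieces, let $\Gamma$ be a finite set of items of level $l+1$. Put
$$
W:=M_\Gamma+P_{l+1}-P_l,\qquad
R:=\Big\{i:\sum_{j\in\operatorname{supp}q'_\Gamma}W_{ij}^2\ge\theta_l\Big\},\qquad
J:=\Big\{j:\sum_{i\in R}W_{ij}^2\ge\theta_l\Big\}. \tag{4.2}
$$
Let $M^+$ agree with $W$ on $R\times J$ and vanish elsewhere. Let $\beta^+$ be obtained from
$$
\tilde\beta:=\beta_\Gamma+r_l^6\,(W-M^+)q_\Gamma \tag{4.3}
$$
by zeroing all entries of absolute value at most $3/r_l$. Finally, put $K^+:=R\cup J\cup\operatorname{supp}\beta^+$. We call $(K^+,\beta^+,M^+)$ the *decoding* of $\Gamma$.

Each cluster $\Gamma$ of level $l+1$ with $K^+\ne\emptyset$ defines one piece of level $l$. This piece has core $K^+$, carries $\beta^+$ and $M^+$, and has length $\Lambda_{l+1}(\Gamma)$.

Informally, a piece summarizes the action of the small entries of $P$. The part that a sparse sample can estimate is stored in $\beta^+$. The rest is kept in $M^+$ for a lower level.

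**Lemma 4.1 (Locality).** *Let $\Gamma$ be a finite set of items of one level, with components $\Gamma_t$.*

1. *If the level is positive, then the decoding of $\Gamma_t$ has its core in $U_{\Gamma_t}$. The decoding of $\Gamma$ is obtained by taking the union of these cores and adding the vectors and the matrices.*
2. *If the level is zero and $h\in\mathbb R$, then $\beta_\Gamma+h(M_\Gamma+P_0)q_\Gamma$ is the sum of the corresponding vectors for the $\Gamma_t$, and the $t$th of these is supported on $U_{\Gamma_t}$. The same holds with $q'$ in place of $q$.*

*Proof.* We use the subscript $t$ for objects computed from $\Gamma_t$. Let $N_t$ be the set of indices within distance one of $K_{\Gamma_t}$ in the graph of the given level.

The matrix $W-W_t$ comes from pieces of other components. Hence $W$ and $W_t$ have the same rows and the same columns at all indices of $U_{\Gamma_t}$. In both matrices, the columns indexed by $K_{\Gamma_t}$ are supported on $N_t$, and the rows indexed by $N_t$ are supported on $U_{\Gamma_t}$.

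Since the sets $U_{\Gamma_t}$ are disjoint, $R$ is the disjoint union of the sets $R_t\subseteq N_t$. It follows that $J$ is the disjoint union of the sets $J_t\subseteq U_{\Gamma_t}$ and that $M^+=\sum_tM_t^+$. In turn, $\tilde\beta=\sum_t\tilde\beta_t$, with $\tilde\beta_t$ supported on $N_t$. Zeroing small entries commutes with sums of disjointly supported vectors, which proves the first claim.

The second claim follows from the same observation about columns, applied to $M_\Gamma+P_0$. ∎

**Lemma 4.2 (Counting).** *For every level $0\le l\le L$ and every $i\in[m]$,*
$$
\sum_{\text{clusters }\Gamma\text{ of level }l:\ i\in U_\Gamma}e^{-\Lambda_l(\Gamma)}\le D_l^{-2}.
$$

*Proof.* We use downward induction on $l$ and write $D:=D_l$. The sum of $e^{-b(\omega)}$ over the atoms with a given core is $(2\zeta(3)-1)^2-1<1$. The sum over the pieces whose core contains a given index is also at most one. Indeed, it is empty for $l=L$, and otherwise Lemma 4.1 and the induction hypothesis apply. Therefore
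$$
\sum_{\omega:\ i\in U_{\{\omega\}}}e^{-b(\omega)}\le2D,\qquad |U_{\{\omega\}}|\le D|K(\omega)|.
$$

Say that a cluster has depth at most $p$ at $i$ if it contains an item $\omega$ with $i\in U_{\{\omega\}}$ from which all its items are reachable in at most $p$ touching steps within the cluster. Let $T_p$ be the maximum over $i$ of the total weight $e^{-\Lambda_l}$ of such clusters, and put $T_{-1}:=0$.

A breadth-first search tree partitions such a cluster into $\omega$ and a set of smaller clusters. Each of these has depth at most $p-1$ at some index of $U_{\{\omega\}}$. Weights multiply over this partition. Hence, if $T_{p-1}\le D^{-2}$, then
$$
T_p\le\max_i\sum_{\omega:\ i\in U_{\{\omega\}}}D^{-4}e^{-b(\omega)-|K(\omega)|/D}\exp\big(|U_{\{\omega\}}|\,T_{p-1}\big)\le2D^{-3}\le D^{-2}.
$$
Letting $p\to\infty$ completes the proof. ∎

### 4.2. From tests to discrepancy

Define
$$
\phi(t):=\min\{\max\{|t|-1,0\},\,g-1\},\qquad\psi(t):=\min\{gt^2,\ |t|,\ g|t|^{1/2}\}.
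$$
The function $\phi$ is 1-Lipschitz, and $0\le\phi\le\psi$. Moreover,
$$
\sum_{p\in\mathbb Z}g^p\phi(t/g^p)=|t|,\qquad\sum_{p\in\mathbb Z}g^p\psi(t/g^p)\le8|t|. \tag{4.4}
$$
The $p$th term of the first sum is the length of $[g^p,g^{p+1}]\cap[0,|t|]$. In the second sum, at most four terms have $|t|/g^p\in[1/g,g^2]$, and each of them equals $|t|$. The other terms form two geometric series, each with sum at most $2|t|$.

Let $\nu$ be the integer with $2^\nu=g^2$. For a finite set $\Gamma$ of items of level zero, put $W_\Gamma:=M_\Gamma+P_0$ and define the *test vectors*
$$
\begin{aligned}
f_k(\Gamma)&:=\phi(\beta_\Gamma+2^kW_\Gamma q_\Gamma)-\phi(\beta_\Gamma+2^{k+1}W_\Gamma q'_\Gamma),\qquad0\le k<\nu,\\
f_\nu(\Gamma)&:=\phi(\beta_\Gamma+2^\nu W_\Gamma q_\Gamma).
\end{aligned}
$$
Write $\langle s,f\rangle_V:=\sum_{i\in V}s_if_i$. We call a signing $s$ *admissible* if
$$
|\langle s,f_k(\Gamma)\rangle_V|\le4\sqrt{\Lambda_0(\Gamma)}\;\|f_k(\Gamma)\|\qquad(0\le k\le\nu) \tag{4.5}
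$$
for every cluster $\Gamma$ of level zero.

For an admissible signing, (4.5) holds for *every* finite set $\Gamma$ of items of level zero. Indeed, by Lemma 4.1 and $\phi(0)=0$, the vector $f_k(\Gamma)$ is the sum of the disjointly supported vectors $f_k(\Gamma_t)$. Costs are additive, so the Cauchy–Schwarz inequality applies.

Fix $x\in\operatorname{Im}P$, and put $N:=\sum_i\psi(x_i)$. Let $u$ be obtained from $x$ by zeroing all entries of absolute value less than $1/g$. The definition of $\psi$ gives
$$
\|x-u\|^2\le\frac Ng,\qquad|\operatorname{supp}u|\le gN,\qquad\sum_j|u_j|^{1/2}\le g^{1/2}N,\qquad\sum_j\min\{|u_j|,g|u_j|^{1/2}\}\le N. \tag{4.6}
$$

The next lemma says that the effect on $u$ of all small entries of $P$ can be described at negligible cost. It is proved in Section 4.3.

**Lemma 4.3 (Localization).** *For each $0\le l\le L$, there are a finite set $\mathcal P_l$ of pieces of level $l$ and a set $E_l\subseteq[m]$ with the following properties. Here $\beta_l:=\beta_{\mathcal P_l}$ and $M_l:=M_{\mathcal P_l}$.*

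1. *Each nonzero entry $(M_l)_{ij}$ equals $P_{ij}$ and has absolute value at most $\theta_l$.*
2. *$|(\beta_l+(M_l+P_l)u-Pu)_i|\le5/r_l$ for all $i\notin E_l$.*
3. *$|E_l|\le15N/r_l^2$ and $\Lambda_l(\mathcal P_l)\le N/r_l$.*

By a *random rounding* of $v\in\mathbb R^m$ we mean a vector $q$ with independent coordinates $q_j\in\{\lfloor v_j\rfloor,\lceil v_j\rceil\}$ and $\mathbb Eq=v$. It satisfies
$$
\operatorname{Var}q_j\le\min\{1,|v_j|\}=\mathbb P(q_j\ne0),\qquad
\mathbb E\ln(1+|q_j|)\le\ln(1+|v_j|)\le\min\{|v_j|,|v_j|^{1/2}\}. \tag{4.7}
$$
For integer vectors $q,q'$, let $\mathcal A(q,q')$ be the set of atoms $(j,q_j,q'_j)$ with $(q_j,q'_j)\ne(0,0)$. Write $b(\mathcal A)$ for the total length of a set of atoms. Every atom has length at least two, so
$$
|\mathcal A|\le b(\mathcal A),\qquad\Lambda_l(\mathcal A)\le C\,b(\mathcal A)\ln r_l. \tag{4.8}
$$

**Proposition 4.4.** *Every admissible signing satisfies (2.2).*

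*Proof.* It suffices to show that, for every $x\in\operatorname{Im}P$,
$$
|\langle s,\phi(x)\rangle_V|\le Cg^{-1/2}(\ln g)^{3/2}N. \tag{4.9}
$$
Indeed, applying (4.9) to the vectors $x/g^p$ and summing with the help of (4.4) gives (2.2).

Apply Lemma 4.3 with $l=0$. Put $W:=M_0+P_0$ and $z:=\beta_0+Wu$. Each entry of $W$ is either zero or the corresponding entry of $P$. By (2.1), the columns of $W$ therefore have squared norm at most $1/g$.

For $0\le k\le\nu$, let $q^k$ be independent random roundings of $u/2^k$, and put $z_k:=\beta_0+2^kWq^k$. The signing $s$ stays fixed, and all expectations refer to these roundings. Since $2^k\le g^2$, (4.6) and (4.7) give
$$
\mathbb E\|z_k-z\|^2\le\frac{2^kN}{g},\qquad\mathbb E\sum_j\ln(1+|q_j^k|)\le\frac N{2^k}. \tag{4.10}
$$

*Step 1: the finest approximation.* Write $z_0=x+e+(z-Pu)$, where $e:=P(u-x)+(z_0-z)$. The second summand of $e$ has mean zero, so $\mathbb E\|e\|^2\le2N/g$. We estimate $|\phi(z_0)_i-\phi(x)_i|$ in three cases.

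- If $i\in E_0$, the difference is at most $g$. There are at most $15N/g^4$ such indices.
- If $i\notin E_0$ and $|x_i|\ge1/2$, it is at most $|e_i|+5/g^2$. There are at most $2N$ such indices.
- If $i\notin E_0$ and $|x_i|<1/2$, it is at most $\max\{|e_i|-1/4,0\}\le e_i^2$.

Summing and using the Cauchy–Schwarz inequality, we obtain
$$
\mathbb E\|\phi(z_0)-\phi(x)\|_1\le CN/\sqrt g. \tag{4.11}
$$
In particular, $\mathbb E\|\phi(z_0)\|^2\le g\,\mathbb E\|\phi(z_0)\|_1\le CgN$.

*Step 2: the increments.* Put $\Gamma^k:=\mathcal P_0\cup\mathcal A(q^k,q^{k+1})$, with $q^{\nu+1}:=0$. Then $f_k(\Gamma^k)=\phi(z_k)-\phi(z_{k+1})$ for $k<\nu$, and $f_\nu(\Gamma^\nu)=\phi(z_\nu)$. Hence
$$
\phi(z_0)=\sum_{k=0}^\nu f_k(\Gamma^k).
$$
For every $0\le k\le\nu$, we have
$$
\mathbb E\|f_k(\Gamma^k)\|^2\le C\,\frac{2^kN}g,\qquad\mathbb E\Lambda_0(\Gamma^k)\le C\,\frac{N\ln g}{2^k}.
$$
For $k<\nu$, the first bound follows from (4.10) and the Lipschitz property. For $k=\nu$, it follows from $\|\phi(z_\nu)\|\le\|\phi(z_0)\|+\|z_\nu-z_0\|$, Step 1 and $2^\nu/g=g$. The second bound follows from (4.8), (4.10) and $\Lambda_0(\mathcal P_0)\le N/g^2\le N/2^k$.

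Inequality (4.5) holds for every outcome of the roundings. Taking expectations and applying the Cauchy–Schwarz inequality, we get
$$
\mathbb E|\langle s,f_k(\Gamma^k)\rangle_V|\le CN\sqrt{(\ln g)/g}.
$$
Adding these $\nu+1\le C\ln g$ estimates to (4.11) proves (4.9). ∎

### 4.3. Proof of Lemma 4.3

For $l=L$, take $\mathcal P_L=E_L=\emptyset$. Suppose that the claim holds at level $l+1$, and abbreviate
$$
r:=r_l,\qquad\theta:=\theta_l=r^{-28},\qquad h:=r^6,\qquad Q:=N/r^2 .
$$
Let $q,q'$ be independent random roundings of $u/h$. Put $\mathcal A:=\mathcal A(q,q')$ and $\Gamma:=\mathcal P_{l+1}\cup\mathcal A$. We decode $\Gamma$ by (4.2) and (4.3), and let $\mathcal P_l$ consist of the pieces defined by its components. By Lemma 4.1, we have $\beta_l=\beta^+$ and $M_l=M^+$, and the cores of these pieces partition $K^+$.

The matrix $W=M_{l+1}+P_{l+1}-P_l$ does not depend on the roundings. By property 1 at level $l+1$, each of its nonzero entries equals the corresponding entry of $P$ and has absolute value at most $\theta$. This proves property 1 at level $l$. It also shows that all rows and columns of $W$ have norm at most one.

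Put $p_j:=\min\{1,|u_j|/h\}$ and $\xi:=hq-u$. The coordinates of $\xi$ are independent and centered, with $|\xi_j|\le h$ and $\mathbb E\xi_j^2\le h^2p_j$. By (4.6), $\sum_j(|u_j|/h)^{1/2}\le Q$. Hence
$$
\sum_jp_j\le Q,\qquad\mathbb E\,b(\mathcal A)\le6Q.
$$

*Step 1: few rows are estimated badly.* Let
$$
Z:=\{i:|((W-M^+)\xi)_i|>1/r\}.
$$
We claim that $\mathbb E|Z|\le8Q$. Put $\mu_i:=\sum_jW_{ij}^2p_j$, so that $\sum_i\mu_i\le Q$.

Suppose first that $\mu_i\ge2\theta$. The sum that decides in (4.2) whether $i\in R$ has mean $\mu_i$ and variance at most $\theta^2\mu_i$. By Chebyshev's inequality,
$$
\mathbb P(i\notin R)\le4\theta^2/\mu_i\le\mu_i .
$$
Suppose next that $\mu_i<2\theta$. Then
$$
\mathbb E(W\xi)_i^4\le3(h^2\mu_i)^2+\theta^2h^4\mu_i\le7h^4\theta\mu_i,
$$
and so $\mathbb P(|(W\xi)_i|>1/r)\le7r^4h^4\theta\mu_i=7\mu_i$. The rows of $M^+$ outside $R$ vanish. The two cases together therefore give $\mathbb E|Z\setminus R|\le7Q$.

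For the rows in $R$, condition on $q'$. This fixes $R$ and $J$ and does not affect $\xi$. By the definition of $J$,
$$
\mathbb E\Big[\sum_{i\in R}((W-M^+)\xi)_i^2\;\Big|\;q'\Big]=\sum_{j\notin J}\mathbb E\xi_j^2\sum_{i\in R}W_{ij}^2\le\theta h^2Q.
$$
Hence $\mathbb E|Z\cap R|\le r^2\theta h^2Q\le Q$, which proves the claim.

We now fix an outcome with $|Z|+b(\mathcal A)\le14Q$ and put $E_l:=E_{l+1}\cup Z$. Then $|E_l|\le15N/r^4+14Q\le15Q$, as required.

*Step 2: the error.* By (4.3),
$$
\tilde\beta+(M^++P_l)u-Pu=\big(\beta_{l+1}+(M_{l+1}+P_{l+1})u-Pu\big)+(W-M^+)\xi .
$$
Therefore
$$
|(\tilde\beta+(M^++P_l)u-Pu)_i|\le\frac5{r^2}+\frac1r\le\frac2r\qquad(i\notin E_l). \tag{4.12}
$$
Passing from $\tilde\beta$ to $\beta^+$ changes each entry by at most $3/r$. This proves property 2.

*Step 3: the size of the cores.* We have $|\operatorname{supp}q'|\le b(\mathcal A)\le N$. The rows and columns of $W$ have norm at most one, so (4.2) gives $|R|\le N/\theta$ and $|J|\le N/\theta^2$.

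Let $X$ be the set of indices within distance one of $\operatorname{supp}u$ in $G_l$, and let $Y:=\{i:|(Pu-u)_i|>1/r\}$. By (4.6), $|X|\le gN/\theta^2$. Since $Px=x$, we have $Pu-u=(P-I)(u-x)$, and hence $|Y|\le r^2N$.

Suppose that $i\notin E_l\cup R\cup X\cup Y$. Then $(M^+u)_i=(P_lu)_i=u_i=0$ and $|(Pu)_i|\le1/r$. By (4.12), $|\tilde\beta_i|\le3/r$, so $\beta_i^+=0$. Consequently,
$$
|K^+|\le|E_l|+|R|+|J|+|X|+|Y|\le N/\theta^3 .
$$

*Step 4: the cost.* By property 3 at level $l+1$ and (4.8),
$$
\Lambda_{l+1}(\Gamma)\le N/r^2+CQ\ln r\le CQ\ln r .
$$
The lengths of the pieces in $\mathcal P_l$ sum to at most $\Lambda_{l+1}(\Gamma)$. Each of these lengths is at least $4\ln D_{l+1}\ge4\ln D_l$. Thus (4.1) gives
$$
\Lambda_l(\mathcal P_l)\le2\Lambda_{l+1}(\Gamma)+\frac{|K^+|}{D_l}\le\frac{CN\ln r}{r^2}+N\theta\le\frac Nr,
$$
because $r\ge g^2$ is large. This completes property 3 and the induction. ∎

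## 5. Implementation of the signing

There are infinitely many tests (4.5). We enforce only those of the *short* clusters, meaning the clusters of cost at most
$$
\Lambda_*:=\ln(m/\delta).
$$

### 5.1. Listing the short clusters

By Lemma 4.2, each level has at most $me^{\Lambda_*}=m^2/\delta$ short clusters. A cluster of level $l$ costs at least $4\ln D_l$, so short clusters occur only at the first $O(\ln\Lambda_*)$ levels. We process these levels from the highest to the lowest.

Every item of a short cluster has length at most $\Lambda_*$. The atoms of such length have $|q|,|q'|\le e^{\Lambda_*/3}$ and can be listed directly. The pieces of such length come from decoding the short clusters of the level above, which have already been listed.

A short cluster with more than one item remains a short cluster after a leaf of its spanning tree is removed. We can therefore start with single items and repeatedly add one touching item, discarding duplicates and sets whose cost exceeds $\Lambda_*$. This produces all short clusters, and all their test vectors at level zero, in time polynomial in $m/\delta$.

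### 5.2. Resampling

We use the constructive local lemma in the following form.

**Proposition 5.1 (Moser and Tardos [16]; Haeupler, Saha and Srinivasan [9]).** *Let $\mathcal F$ be a finite family of events determined by finitely many independent random variables. For an event $F$ determined by these variables, let $\partial F$ be the set of events in $\mathcal F\setminus\{F\}$ that share a variable with $F$. Suppose that numbers $0<w_F<1$ satisfy*
$$
\mathbb P(F)\le w_F\prod_{F'\in\partial F}(1-w_{F'})\qquad(F\in\mathcal F).
$$
*Sample all variables and, while some event in $\mathcal F$ holds, resample the variables of one such event. Then the expected number of resamplings is at most $\sum_{F\in\mathcal F}w_F/(1-w_F)$. Moreover, any event $F\notin\mathcal F$ holds at termination with probability at most $\mathbb P(F)\prod_{F'\in\partial F}(1-w_{F'})^{-1}$.*

*Proof of Theorem 2.3.* Let the variables be independent uniform signs $s_1,\dots,s_m$. For a cluster $\Gamma$ of level zero, write $\Lambda:=\Lambda_0(\Gamma)$, and let $F_\Gamma$ be the event that (4.5) fails for some $k$. This event depends only on the signs in $U_\Gamma$. By Hoeffding's inequality and $e^\Lambda\ge D_0^4$,
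$$
\mathbb P(F_\Gamma)\le2(\nu+1)e^{-8\Lambda}\le e^{-7\Lambda}.
$$

Let $\mathcal F$ consist of the events of the short clusters, and put $w_{F_\Gamma}:=e^{-\Lambda}\le1/2$. For any cluster $\Gamma$, short or not, Lemma 4.2 and (4.1) give
$$
\sum_{F'\in\partial F_\Gamma}w_{F'}\le\frac{|U_\Gamma|}{D_0^2}\le\sum_{\omega\in\Gamma}\frac{|K(\omega)|}{D_0}\le\Lambda .
$$
Hence $\prod_{F'\in\partial F_\Gamma}(1-w_{F'})\ge e^{-2\Lambda}$, and the hypothesis of Proposition 5.1 holds.

By Lemma 4.2, the expected number of resamplings is at most $2m$. By Section 5.1, a failed test can be found in polynomial time.

At termination, all short clusters pass their tests. The probability that some other cluster fails is at most
$$
\sum_{\Gamma:\ \Lambda_0(\Gamma)>\Lambda_*}e^{-5\Lambda_0(\Gamma)}\le me^{-4\Lambda_*}\le\delta .
$$
The output is thus admissible with probability at least $1-\delta$, and Proposition 4.4 applies. ∎

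## 6. Examples of applications

**Example 6.1 (Least absolute deviations).** Let $f(y):=\|Ay-b\|_1+\Psi(y)$, where $\Psi\ge0$ is an arbitrary regularizer or the indicator of a feasible set. Apply Theorem 3.2 to the column space of $[A\ \ b]$. This gives a weighted problem with $O(n\varepsilon^{-2}\ln^3(2/\varepsilon))$ observations. Each minimizer $\tilde y$ of that problem satisfies $f(\tilde y)\le\frac{1+\varepsilon}{1-\varepsilon}\inf f$. The same observations work for all $\Psi$ simultaneously.

**Example 6.2 (Zonotopes).** The support function of $Z:=\sum_i[-a_i,a_i]$ is $\|Ay\|_1$. Theorem 3.2 therefore constructs a zonotope $\tilde Z$, with the number of generators given by (1.2), such that $(1-\varepsilon)Z\subseteq\tilde Z\subseteq(1+\varepsilon)Z$. Theorem 3.4 constructs one with at most $1.01n$ generators such that $\tilde Z\subseteq Z\subseteq C\tilde Z$.

## 7. Conclusion

We have shown that $\ell_1$ sparsifiers with a linear number of rows can be found in randomized polynomial time. The hardness of checking a sparsifier does not prevent this, because only polynomially many local tests have to be enforced. Volume sampling then reduces the number of rows to $(1+\gamma)n$ at a distortion independent of the dimension.

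The following questions remain open.

- **Dependence on the accuracy.** Can the factor $\ln^3(2/\varepsilon)$ in (1.2) be removed in polynomial time? Can the distortion in Theorem 3.4 be made polynomial in $1/\gamma$?
- **Deterministic methods.** The long tests are handled by randomness alone, and the output comes with no certificate. We do not know a deterministic polynomial-time method with the same guarantees.
- **Practical variants.** The constants in our analysis are very large, and we make no claim of practical efficiency. A simpler family of tests would be needed for that.
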